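# Succinct Self-Indexes with Sublogarithmic Locating Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Compressed self-indexes store a text in space close to its entropy and count the occurrences of a pattern quickly. Reporting where those occurrences are is much slower. The indexes that keep a single compressed copy of the text do it by sampling the suffix array, spending $(n\log n)/s$ extra bits to locate each occurrence in $s$ steps. On small alphabets, making the extra space negligible then costs more than logarithmic time per occurrence.

We prove that this trade-off is not optimal. A text of length $n$ over an alphabet of polylogarithmic size can be stored in $nH_k+o(n)$ bits so that any entry of its suffix array is computed in $\sqrt{\log n}\,(\log\log n)^{O(1)}$ time. The resulting self-index locates each occurrence within that time. We also give a general trade-off, which covers larger alphabets, and a version for repetitive texts.

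The main tool answers the queries of a wavelet tree on top of an existing representation of a sequence, with negligible extra space. It also yields orthogonal range reporting in $n\log n+o(n\log n)$ bits and $\sqrt{\log n}\,(\log\log n)^{O(1)}$ time per point.

## 1 Introduction

Large text collections are searched through indexes, and an index is most useful when it fits in main memory. A *self-index* replaces the text by a compressed structure that can both search it and reproduce any part of it. Ideally it is *succinct*: its size is that of the compressed text plus lower-order terms.

Succinct self-indexes have existed since the work of Ferragina and Manzini [FM05] and of Grossi, Gupta and Vitter [GGV03]. Their weak point is locating. To find where a suffix starts, they move along the text one symbol at a time until they reach a position that was stored explicitly. Let $\sigma$ be the alphabet size and $L=\log_\sigma n$. A stored position takes as much space as $L$ symbols, so extra space $\varepsilon n\log\sigma$ means walks of $L/\varepsilon$ steps. The known way to shorten the walks substantially is to store further copies of the text at coarser scales [GV05], and this gives up succinctness.

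Kreft [Kre10] identifies this sampling as the main drawback of the run-length compressed suffix array, and develops an LZ77-based index that avoids it. That index meets a similar cost elsewhere. It reports its primary occurrences with a wavelet tree, which is succinct but descends one bit at a time. We reduce both costs to about their square root, with no change in the leading term of the space.

The idea is to cut the text into phrases of about $s$ symbols and store it only at that scale. A step then crosses a whole phrase, and a walk takes $L/(\varepsilon s)$ steps. The difficulty is that a suffix starting inside a phrase has no entry of its own. We find its phrase by *inverting* the map from phrases to their suffixes. The inversion splits into small independent instances, whose pointers take about $s\log\sigma$ bits instead of $\log n$. For this reason it needs only about $s$ steps, and the two costs balance near $s=\sqrt L$.

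### 1.1 Contributions

Throughout, $\lambda=\lceil\log\log n\rceil$, and $\tilde O(\cdot)$ hides a factor $\lambda^{O(1)}$. All query times are worst case.

**Section 3.** Given access to a sequence of words of length at most $K$, we support rank and select for every *prefix* of those words in $\tilde O(K/\delta^3)$ time. The extra space is essentially a fraction $\delta$ of the plain size of the sequence (Theorem 3.5).

**Section 4.** This is the main result (Theorem 4.8). For any $\lambda L^{-1/4}\le\varepsilon\le1$, we represent a text in
$$nH_k+O(\varepsilon n\log\sigma)\ \text{ bits}$$
and compute any entry of its suffix array, or of the inverse, in time
$$\tilde O\big(\sqrt{\log_\sigma n}\,/\,\varepsilon^2\big).$$
To our knowledge, no previous index with leading term $nH_k$ or $n\log\sigma$ and extra space $o(n\log\sigma)$ locates in time $O(\log^{\theta}n)$ on small alphabets, for any constant $\theta<1$. We achieve it for every $\theta>1/2$.

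**Section 5.** We store $n$ points of an $n\times n$ grid in $n\log n+o(n\log n)$ bits and report the $occ$ points in a rectangle in $\tilde O((1+occ)\sqrt{\log n})$ time (Theorem 5.1). The best bound we know in this space is $O((1+occ)\log n/\log\log n)$ [BHMM09].

### 1.2 Outline

Section 2 fixes the notation and reviews earlier work. Section 3 develops the tool, which Sections 4 and 5 use independently of each other. Section 6 states what remains open.

## 2 Basic Concepts

Logarithms are in base 2. We use a RAM with words of $\Theta(\log n)$ bits, multiplication and division.

### 2.1 Strings and Entropy

The text $T[0,n-1]$ is over the alphabet $[0,\sigma-1]$. Its last symbol, `$`, is the smallest one and occurs only once. We read $T$ cyclically, so positions are taken modulo $n$. We write $n_w$ for the number of cyclic occurrences of a word $w$, and $w^{rev}$ for its reverse. The $k$-th order empirical entropy $H_k=H_k(T)$ is defined as usual [Man01] and is nonincreasing in $k$.

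**Lemma 2.1.** *It holds that $nH_k=\sum_{p}\log\big(n_{T[p+1,p+k]}\,/\,n_{T[p,p+k]}\big)$.*

*Proof.* By definition, $nH_k$ adds $\log(n_w/n_{wc})$ for each text symbol $c$ preceded by a context $w$ of length $k$. Contexts that wrap around contain the terminator, so they are unique and contribute zero. Hence $nH_k=\sum_p\log(n_{T[p,p+k-1]}/n_{T[p,p+k]})$. Shifting $p$ by one in the numerators does not change the sum. ∎

### 2.2 Suffix Arrays

The suffix array $A[0,n-1]$ lists the text positions in lexicographic order of their suffixes. We call $A^{-1}[p]$ the *rank* of position $p$, and define $\Psi(i)=A^{-1}[A[i]+1]$. We use the following standard fact.

**Fact 2.2.** *The ranks of the positions at which a given word of length $d$ starts form an interval, and $\Psi^d$ is strictly increasing on it. In particular, if $T[p]=T[p']$, then*
$$|A^{-1}[p]-A^{-1}[p']|\le|A^{-1}[p+1]-A^{-1}[p'+1]|.$$

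### 2.3 Dictionaries

A *predecessor structure* stores a static set of $O(\log n)$-bit integers, with $O(\log n)$ bits of data attached to each. It takes $O(\log n)$ bits per element and finds predecessors and successors in $O(\lambda)$ time [Wil83]. For denser sets we need a smaller structure.

**Lemma 2.3.** *A set of $m$ integers in $[1,N]$, $N\le n$, each with a value of $v=O(\log n)$ bits, can be stored in $O(m(\lambda+v)+N/\log^6n+\log n)$ bits. Membership, rank and value retrieval take $O(\lambda)$ time.*

*Proof.* Cut $[1,N]$ into ranges of length $\lceil\log n\rceil^7$, and store the number of elements before each range. List the elements in order, each as an offset within its range followed by its value. A query is a binary search inside one range. ∎

### 2.4 Permutations and Function Inversion

A permutation can be inverted with $O(t)$ evaluations by storing a backward pointer every $t$ steps along its cycles [Hel80, MRRR03]. Together with monotone minimal perfect hashing [BBPV09], this idea supports rank and select for whole symbols on top of an accessible sequence [GMR06, BHMR11, GOR10]. Perfect hashing costs at least a constant number of bits per key. We cannot pay that once for every prefix length, since on a binary alphabet it would amount to another copy of the text.

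For functions that are not injective, the chains merge. Hellman's method [Hel80], made rigorous by Fiat and Naor [FN99], then needs time at least quadratic in $t$. Function inversion has been related to substring search in [CK19] and applied to searching implicit sets in [ACDI24].

### 2.5 Range Search

A wavelet tree represents $n$ points, one per column of an $n\times n$ grid, in $n\log n+o(n\log n)$ bits and reports each point of a rectangle in $O(\log n)$ time [MN07]. Bose et al. [BHMM09] save a factor $\log\log n$ in time. Chan, Larsen and Pătraşcu [CLP11] reach $O(\log^\theta n)$ time per point for any constant $\theta>0$, with a space factor that grows like $1/\theta$.

### 2.6 Self-Indexes

Table 1 shows the main trade-offs for accessing the suffix array.

| Index | Space in bits | Time for $A[i]$ |
|---|---|---|
| Several levels [GV05] | $O(\theta^{-1}n\log\sigma)$ | $O(\log^\theta n)$ |
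| Sampling [FMMN07] | $nH_k+o(n)+O((n\log n)/s)$ | $O(s)$ |
| The same, with $s=\log^{1+\theta}n$ | $nH_k+o(n)$ | $O(\log^{1+\theta}n)$ |
| This paper | $nH_k+o(n)$ | $\tilde O(\sqrt{\log n})$ |

*Table 1: Bounds for polylogarithmic $\sigma$. Here $\theta>0$ is any constant.*

The levels of [GV05] can be compressed [GGV03], but each still represents the whole text, and time near $\sqrt L$ takes at least two of them. The $r$-index [GNP20] locates without regular sampling in $O(r\log n)$ bits, where $r$ is the number of runs in the Burrows–Wheeler transform. This is small only for very repetitive texts. Inverse suffix array queries have recently been studied on their own [Tha26], and we do not claim the best bound for them.

Combining a sparse set of suffixes with a two-dimensional search goes back to [KU96]; see also [CHSTV15]. The closest precedent for Section 4 is the index of Kempa and Kociumaka [KK23]. It reduces suffix array queries to prefix rank and select on the words that precede a locally consistent set of positions, and uses $O(n\log\sigma)$ bits. We follow that reduction, with a different choice of positions. What is new is that one compressed copy of those words serves both for the prefix queries and for moving quickly along the text.

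## 3 Prefix Queries on a Sequence

**Definition 3.1.** Let $W[1,N]$ be a sequence of words and $\beta$ a nonempty word. Then $prank_\beta(i)$ is the number of entries of $W[1,i]$ that have $\beta$ as a prefix, and $pselect_\beta(j)$ is the position of the $j$-th such entry of $W$. The operations $rank_\beta$ and $select_\beta$ do the same for the entries equal to $\beta$. The value $rank_{W[i]}(i)$ is the *partial rank* of $i$.

In this section $1/\log n\le\delta\le1$, and $t\le\log^{O(1)}n$ is a positive integer. The integer $B\le n^{o(1)}$ is a multiple of $\lceil\log n\rceil^8$.

### 3.1 Inverting a Function

We use Hellman's chains, with one change. When two chains are about to merge, we divert one of them with an exception of $O(\lambda)$ bits, which is much cheaper than a pointer. This keeps the query time linear in $t$.

**Lemma 3.2.** *Let $f:[1,B]\to[1,B]$ take each value at most $b\le\log^2n$ times. There is a structure of expected size $O(B(\delta+\lambda\log B/t))$ bits that lists $f^{-1}(v)$ with $O(bt\lambda^3/\delta)$ evaluations of $f$ and $O(\lambda)$ further time per evaluation. It uses random tables of $B\log^{O(1)}n$ bits that do not depend on $f$.*

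*Proof.* Let $M=\lfloor\delta B/(2b\lambda^2)\rfloor$ and $\varphi=M/B$. Then $M\ge2$, $\varphi=\Theta(\delta/(b\lambda^2))$ and $b\varphi\le1/2$.

*One trail.* Take tables $h(v)$ and $h'(x,j)$, for $v,x\in[1,B]$ and $j\ge1$, with independent uniform entries in $[1,B]$. We build a *trail* $x_1,\dots,x_M$, starting from a uniform $x_1$. Given $x_1,\dots,x_i$, let $v=f(x_i)$.

- Step $i$ is *regular* if $v\notin\{f(x_1),\dots,f(x_{i-1})\}$ and $h(v)\notin\{x_1,\dots,x_i\}$. In this case $x_{i+1}=h(v)$.
- Otherwise, $x_{i+1}=h'(x_i,j)$ for the least $j$ that gives an unvisited element.

We need to inspect $h(v)$ only when $v$ is new, so each step reads only entries that were never read before. Hence $x_{i+1}$ is uniform among the unvisited elements, and the trail is a uniformly random sequence of $M$ distinct elements.

Condition on $x_i=x$. Some earlier element has the same value of $f$ with probability at most $(b-1)\varphi$. If none does, $h(f(x))$ is already visited with probability at most $\varphi$. So step $i$ is irregular with probability at most $b\varphi$.

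Say that the trail *covers* $x$ if $x=x_i$ for a regular step $i<M$. This happens with probability at least $\frac{M-1}{B}(1-b\varphi)\ge\varphi/4$.

*The structure.* We build $R=\lceil8\lambda/\varphi\rceil=O(b\lambda^3/\delta)$ independent trails, each with its own tables. Each trail keeps two dictionaries of Lemma 2.3.

1. The first holds the element $x_i$ of each irregular step, with its index $j$.
2. The second holds the *checkpoints* $x_1,x_{1+t},x_{1+2t},\dots$ and $x_M$. Each one except $x_1$ stores a pointer to the preceding checkpoint.

Each attempt with $h'$ succeeds with probability at least $1/2$. Thus all indices $j$ are at most $\log^2n$, except with probability $n^{-\omega(1)}$, and we keep only that part of $h'$.

An element is covered by no trail with probability at most $e^{-2\lambda}\le1/\log^2n$. For each such $x$ we store the pair $(f(x),x)$ in a predecessor structure.

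*Space.* The uncovered elements take $O(B/\log n)$ expected bits. Since $RM=O(\lambda B)$, the irregular steps take $O(RM\cdot b\varphi\cdot\lambda)=O(\delta B)$ expected bits. The checkpoints take $O(R(M/t+1)\log B)$ bits. As $R=O(\log^4n)$, the terms $R\log B$ and $R(B/\log^6n+\log n)$ are $O(\delta B)$. The total is as claimed.

*Query.* For each trail, start at $y=h(v)$ and make $2t$ moves. A move goes to $h'(y,j)$ if $y$ is in the first dictionary with index $j$, and to $h(f(y))$ otherwise. There is one exception: the first time we meet a checkpoint that has a pointer, we follow the pointer. We report each visited $y$ with $f(y)=v$, add the stored uncovered elements with value $v$, and remove duplicates.

Suppose the trail covers $x=x_i$ and $f(x)=v$. Then the walk starts at $x_{i+1}$ and follows the trail. In fewer than $t$ moves it reaches the first checkpoint of index at least $i+1$. It jumps to the preceding checkpoint, whose index is at most $i$, and reaches $x_i$ in fewer than $t$ further moves. So all of $f^{-1}(v)$ is found with $O(Rt)$ evaluations. ∎

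### 3.2 Classifying the Keys

We next build the function to be inverted. It maps each key to a small class, in such a way that the class of the $j$-th smallest key is easy to find. The use of buckets and prefix signatures comes from monotone hashing [BBPV09].

**Lemma 3.3.** *Let $X$ be a set of $B$ keys of $u\le\log n$ bits, and let $1\le b\le\log^2n$. We can partition $X$ into classes of at most $b$ keys, numbered within $[1,B]$, and build a structure of $O(B\lambda/b)$ bits that answers the following in $O(\lambda)$ time without accessing $X$.*

1. *Given $x\in X$, return its class. If $b=1$, return also its rank in $X$.*
2. *Given $j$, return the class of the $j$-th smallest key and the rank of that key within its class.*
3. *Given any $u$-bit integer $y$, return an interval of length $O(\log^3n)$ that contains the number of keys not exceeding $y$.*

*Proof.* Cut the sorted keys into groups of $U=\lceil\log n\rceil^3$, and store the group minima in a predecessor structure. This takes $O(B/\log^2n)$ bits, finds the group of a key, and answers query 3.

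For each group we build a decision tree. Consider a node holding a set $Y$ of more than $b$ keys. Start from the empty prefix, and repeatedly extend it by the bit that keeps more keys of $Y$, until at most $2|Y|/3$ keys remain. The resulting prefix $\nu$ is shared by more than $|Y|/3$ keys. The node splits $Y$ according to whether a key starts with $\nu$. The leaves are the classes. Each has more than $b/3$ keys, so the tree has $O(U/b)$ nodes and depth $O(\lambda)$.

We do not store $\nu$. Consider the nonzero differences between $\nu$ and the $|\nu|$-bit prefixes of the keys in $Y$. Their product has absolute value below $2^{uU}$, so one of the first $uU$ primes, say $q$, divides none of them. The node stores $|\nu|$, $q$ and $\nu\bmod q$, in $O(\lambda)$ bits. This decides the test correctly for every key of $Y$, and answers query 1. For $b=1$, each leaf also stores the rank of its key within the group.

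The keys that start with $\nu$ are consecutive in sorted order. Therefore the tests cut the group into $O(U/b)$ segments, each contained in one class. For each segment we store its start, its leaf, and the number of keys of that leaf in earlier segments, in $O(\l) $ bits with $\l=\lambda$. A binary search on the segments answers query 2. ∎

**Lemma 3.4.** *Let $x_1,\dots,x_B$ be distinct keys of at most $\log n$ bits, where $x_i$ can be computed from $i$ in $O(\lambda)$ time. With $O(B(\delta+\lambda\log B/t))$ expected bits and the tables of Lemma 3.2, we can do the following in $\tilde O(t/\delta^2)$ time: find the index of the $j$-th smallest key, and count the keys not exceeding a given integer.*

*Proof.* Apply Lemma 3.3 with $b=\lceil\lambda/\delta\rceil$, and apply Lemma 3.2 to the function that maps $i$ to the class of $x_i$. To select, use query 2, list the class by inversion, and sort its at most $b$ keys. To count, use query 3 and then binary search with $O(\lambda)$ selections. ∎

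### 3.3 Complete Solution

**Theorem 3.5.** *Let $W[1,N]$, $N\le n$, be a sequence of words of length at most $K$ over an alphabet of size $\sigma$, where $K\ge\lambda$ and $K\log\sigma=o(\log n)$. Suppose any entry can be read in $O(\lambda)$ time. Then*
$$O(\delta NK\log\sigma+N\lambda)+n^{o(1)}$$
*additional bits support $prank$ and $pselect$ in $\tilde O(K/\delta^3)$ time, $rank$ and $select$ in $\tilde O(1/\delta)$ time, and partial rank in $O(\lambda)$ time.*

*Proof.* Let $B=\sigma^K\lceil\log n\rceil^8$, so that $\log B=O(K\log\sigma)$. Pad $W$ with empty words and cut it into *chunks* of $B$ entries.

For $1\le d\le K$, the *$d$-key* of an entry consists of its first $d$ symbols followed by its offset in the chunk. A reserved value replaces those symbols if the entry is shorter than $d$. The *full key* consists of the length of the entry, its symbols and its offset. All keys have $o(\log n)$ bits.

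For each chunk we build the following.

- For each $d$, Lemma 3.4 on the $d$-keys with $t=\lceil\lambda K/\delta\rceil$. This takes $O(\delta B\log\sigma)$ bits for each $d$, and its query time is $\tilde O(K/\delta^3)$.
- Lemma 3.4 on the full keys, with $1$ in place of $\delta$ and $t=\lceil\lambda/\delta\rceil$. This takes $O(B+\delta BK\log\sigma)$ bits, and its query time is $\tilde O(1/\delta)$.
- Lemma 3.3 on the full keys with $b=1$. This takes $O(B\lambda)$ bits.

For each chunk and each word $\beta$ of length at most $K$, we also store two counts. One is the number of entries with prefix $\beta$ in earlier chunks. The other is the number of $|\beta|$-keys of the chunk whose word part is smaller than $\beta$. We store the analogous counts for entries equal to $\beta$ and full keys. For each $\beta$, the counts of the first kind are also kept in predecessor structures, restricted to the chunks that contain a matching entry. All this takes $O(\sigma^K\log n)=o(B)$ bits per chunk.

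Within a chunk, the entries with prefix $\beta$ have consecutive $|\beta|$-keys, in order of position. For $pselect_\beta(j)$, a predecessor search finds the chunk, the counts give the rank of the wanted key, and Lemma 3.4 finds its entry. For $prank_\beta(i)$, we count the keys up to the pair formed by $\beta$ and the offset of $i$, and correct the result with the counts. The operations $rank$ and $select$ work in the same way on full keys. Partial rank uses query 1 of Lemma 3.3.

All chunks share the random tables, which take $n^{o(1)}$ bits. By linearity of expectation and Markov's inequality, with constant probability the total size is within the bound and no index $j$ of Lemma 3.2 exceeds $\log^2n$. We fix such a choice. ∎

## 4 A Succinct Self-Index

Fix a constant $\alpha<1$, which we may assume is at least $1/2$. Let $\lambda L^{-1/4}\le\varepsilon\le1$. Table 2 lists the parameters.

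| Parameter | Value | Meaning |
|---|---|---|
| $s$ | $\lceil\varepsilon\sqrt L\rceil$ | average distance between samples |
| $K$ | $3\lambda s+1$ | maximum length of a phrase |
| $B$ | $\sigma^K\lceil\log n\rceil^8$ | length of a block of ranks |
| $\tau$ | $\lceil L/(\varepsilon s)\rceil$ | maximum number of phrases crossed |
| $\delta$ | $\varepsilon/\lambda$ | parameter of Theorem 3.5 |
| $k$ | $\lfloor\alpha L\rfloor$ | order of the entropy |

*Table 2: Parameters of the index.*

The condition on $\varepsilon$ gives $L\ge\lambda^4$ and $\varepsilon s\ge\lambda^2$. Hence $K\log\sigma=O(\lambda\log n/\sqrt L)=o(\log n)$ and $B=n^{o(1)}$.

### 4.1 Basic Definitions

Cut the ranks into *blocks* of $B$ consecutive ranks. Some blocks will be *marked*, as described in Section 4.4. A text position is a *sample* if its rank lies in a marked block. Let $N$ be the number of samples.

**Definition 4.1.** The *phrase* of a sample $q$ is $T[q-\ell,q-1]$, where $\ell$ is the smaller of $K$ and the distance to the previous sample. It is *complete* if $\ell<K$. The sequence $W[1,N]$ lists the reversed phrases in increasing order of the ranks of their samples.

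**Definition 4.2.** Let $q$ be the first sample after position $p$. If $q-p<K$, the *lead* of $p$, and of its rank, is $T[p,q-1]$. Otherwise $p$ has no lead.

Different phrases occupy disjoint text positions. With $O(\log n)$ bits per block we convert between the rank of a sample and its index in $W$ in constant time.

**Example.** Let $T$ be `abracadabra$`, so $A=[11,10,7,0,3,5,8,1,4,6,9,2]$. Take the toy values $B=2$ and $K=6$, and mark the blocks $\{2,3\}$ and $\{8,9\}$. The samples, in rank order, are $7,0,4,6$, and $W$ is (`d`, `$arba`, `arba`, `ac`). The ranks with lead `a` are 4 and 5. Rank 5 is the second of them, and $pselect_{\mathtt a}(2)=4$ points to the sample of rank 9. Indeed, $A[5]=A[9]-1$.

### 4.2 Encoding

We code each phrase conditioned on the symbols that follow it, in the manner of [GN06, FV07]. Those symbols are determined by the rank of its sample.

**Lemma 4.3.** *The sequence $W$ can be stored in $nH_k+O(N\lambda+n/\log n)$ bits with access time $O(\lambda)$. Within the same bounds, we can obtain the first $k$ symbols of the suffix with a given rank.*

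*Proof.* The words of length $k$ cut the ranks into at most $n^\alpha$ intervals. A predecessor structure on these intervals gives the second claim.

For a word $w$ of length $k$ and a word $\beta$ of length $\ell\le K$, write $z=\beta w$ and define
$$P(\beta\mid w)=\prod_{i=0}^{\ell-1}\frac{n_{z[i,i+k]}}{n_{z[i+1,i+k]}},$$
where $0/0=0$. For fixed $w$ and $\ell$ these values sum to at most 1, because $\sum_c n_{cv}=n_v$ for every word $v$. Sort the words $\beta$ by decreasing value, and code the $j$-th one as $j$ in binary without its leading bit. The code has at most $\log j\le\log(1/P(\beta\mid w))$ bits.

Each phrase is coded using the $k$ symbols $w$ that follow it in $T$. The phrases are disjoint and the terms in Lemma 2.1 are nonnegative, so the codes take at most $nH_k$ bits in total.

We store the length of each phrase. We delimit the codes with an absolute pointer every $\lceil\log n\rceil$ entries and relative pointers in between. This adds $O(N\lambda+\log n)$ bits. Decoding is one lookup in a table indexed by $(w,\ell,j)$, which has $O(\sigma^{k+K})\le n^{\alpha+o(1)}$ entries. ∎

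### 4.3 Moving Between Positions and Samples

A *cell* is a maximal interval of ranks that have the same lead, or no lead, and that are all samples or all non-samples. Marking whole blocks ensures that there are few cells.

**Lemma 4.4.** *For any marking there are $O(n/\log^8n)$ cells.*

*Proof.* The lead of a rank $i$, and whether it is a sample, are determined by its first $K$ symbols and the blocks of $\Psi^d(i)$ for $0\le d<K$. At most $\sigma^K$ pairs of adjacent ranks differ in their first $K$ symbols.

Now fix $d$ and a word of length $d$. By Fact 2.2, the block of $\Psi^d(i)$ changes at most $n/B$ times as $i$ runs over the ranks that start with that word. There are at most $\sigma^K$ words of length less than $K$. Hence the number of cell boundaries is at most $\sigma^K+\sigma^Kn/B$. ∎

We build the structure of Theorem 3.5 on $W$.

**Lemma 4.5.** *With $O(n/\log n)$ further bits we can perform the following moves.*

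1. *Given the rank of a position that has a lead, find the length of the lead and the rank of the next sample, in $\tilde O(K/\delta^3)$ time.*
2. *Given the rank of a sample $q$ and a positive $d<K$ not exceeding the length of its phrase, find the rank of $q-d$, in $\tilde O(K/\delta^3)$ time.*
3. *Given the rank of a sample whose phrase is complete, find the rank of the previous sample, in $O(\lambda)$ time.*

*Proof.* Fix a word $\beta$ of length $d$, with $1\le d<K$. A position $p$ has lead $\beta$ if and only if $p+d$ is a sample whose phrase ends with $\beta$. In that case, $p$ is itself a sample if and only if the phrase equals $\beta$. By Fact 2.2, passing from $p$ to $p+d$ preserves the order of the ranks. Therefore:

- the $j$-th rank with lead $\beta$ corresponds to the $j$-th entry of $W$ with prefix $\beta^{rev}$;
- the $j$-th sample rank with lead $\beta$ corresponds to the $j$-th entry of $W$ equal to $\beta^{rev}$.

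Each cell stores its lead, the number of earlier ranks with that lead, and the number of earlier sample ranks with that lead. Predecessor structures on the cells then convert between a rank and its pair $(\beta,j)$, in either direction and for either numbering. By Lemma 4.4 they fit in the stated space.

Move 1 is now a $pselect$, move 2 is a $prank$, and move 3 is a partial rank. ∎

### 4.4 Choosing the Samples

We would like to mark blocks at random, so that every position has a sample nearby. This can fail when nearby positions fall in the same block, as in a long run of one symbol. We first show that such positions can be handled directly.

A position $p$, and its rank, is *slow* if $|A^{-1}[p+\pi]-A^{-1}[p]|<B$ for some $1\le\pi\le K$. A *stretch* is a maximal interval of slow text positions.

**Lemma 4.6.** *There are $n^{o(1)}$ stretches. With $n^{o(1)}$ bits we can recognize a slow rank and return its position in $O(\lambda)$ time. We can also recognize a slow position and return its rank in $O(K\lambda)$ time.*

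*Proof.* For a word $\beta$ of length $\pi\in[1,K]$ and an integer $g$ with $0<|g|<B$, let $I(\beta,g)$ be the set of ranks $i$ that start with $\beta$ and satisfy $\Psi^\pi(i)=i+g$. The slow ranks are the union of these sets. By Fact 2.2, $\Psi^\pi(i)-i$ is nondecreasing on the ranks that start with $\beta$, so $I(\beta,g)$ is an interval.

On this interval $A[i+g]=A[i]+\pi$. Hence it splits into at most $|g|$ *progressions*, each with ranks $i,i+g,i+2g,\dots$ and positions $p,p+\pi,p+2\pi,\dots$. A progression with several terms does not wrap around the text, since then $\beta$ occurs twice and cannot contain the terminator. There are $O(\sigma^KB^2)=n^{o(1)}$ progressions in total. We store the first term and the length of each.

To search by rank, cut the ranks at the endpoints of all the intervals, and store for each piece one interval that covers it, if there is any. A predecessor search finds the piece, and the rank modulo $|g|$ identifies the progression.

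To search by position, note that the progressions with a given $\pi$ are disjoint. For each $\pi\le K$ we make one predecessor search among the first terms congruent to $p$ modulo $\pi$.

Finally, let $p$ be a term of a progression other than the first. Both $p-\pi$ and $p$ start with $\beta$, so $T[p-1]=T[p-1+\pi]$. By Fact 2.2, the ranks of $p-1$ and $p-1+\pi$ differ by at most $|g|$, so $p-1$ is slow. Thus every stretch begins with the first term of a progression. ∎

A position is *stranded* if it is not slow and has no sample among the $K-1$ positions before it, or none among the $K-1$ positions after it.

**Lemma 4.7.** *There is a marking with $N=O(n/s)$ samples and $O(n/\log^3n)$ stranded positions.*

*Proof.* Mark each block independently with probability $1/s$. The expected number of samples is $n/s$.

By Lemma 4.6, only $n^{o(1)}$ non-slow positions are within distance $K$ of a slow one. Let $p$ be any other non-slow position. The $K-1$ positions after $p$ have their ranks in different blocks, because otherwise one of them would be slow. The same holds for the $K-1$ positions before $p$. So $p$ is stranded with probability at most
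$$2(1-1/s)^{3\lambda s}\le2/\log^3n.$$
By Markov's inequality, with probability at least $1/2$ both counts are within four times their expectations. ∎

We fix such a marking. The following positions are called *explicit*:

- the stranded positions;
- the first sample of each stretch that contains a sample;
- every $\tau$-th sample in text order, starting with the first.

We store them with their ranks in predecessor structures, searchable by position and by rank. A further one holds only the explicit samples, by position.

A position is *easy* if it is slow or explicit. For an easy position we can convert directly between position and rank. Any other position has a sample at distance less than $K$ on both sides.

### 4.5 Query Time

**Computing $A[i]$.** If rank $i$ is easy, we answer directly. Otherwise it has a lead, and move 1 takes us to the next sample. While the current sample is not easy, its phrase is complete, and we apply move 3. After at most $\tau$ such moves we reach an easy sample. We add to its position the lengths of the phrases crossed, and subtract the length of the lead.

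**Computing $A^{-1}[p]$.** If $p$ is easy, we answer directly. Otherwise let $q^*$ be the first explicit sample after $p$.

No sample strictly between $p$ and $q^*$ is slow. If one were, its stretch would begin after $p$, and the first sample of that stretch would be an explicit sample before $q^*$. So neither $p$ nor those samples are easy, and each is followed by a sample at distance less than $K$.

Start at $q=q^*$. While the phrase of $q$ is shorter than $q-p$, it is complete, and we apply move 3. After at most $\tau$ moves, $q$ is the first sample after $p$. Move 2 with $d=q-p$ then gives the rank of $p$.

Both queries take time
$$\tilde O(K/\delta^3)+O(\tau\lambda+K\lambda)=\tilde O\Big(\frac{s}{\varepsilon^3}+\frac{L}{\varepsilon s}\Big)=\tilde O\Big(\frac{\sqrt L}{\varepsilon^2}\Big).$$

### 4.6 Space and Construction

Apart from the $nH_k$ bits of the codes, the components take the following space.

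| Component | Bits |
|---|---|
| Pointers, lengths and partial ranks | $O(N\lambda)=O(n\lambda/s)=O(\varepsilon n)$ |
| Prefix queries | $O(\delta NK\log\sigma)=O(\varepsilon n\log\sigma)$ |
| Every $\tau$-th sample | $O((N/\tau)\log n)=O(\varepsilon n\log\sigma)$ |
| Everything else | $O(n/\log n)=O(\varepsilon n)$ |

*Table 3: Extra space of the index.*

Given $A$ and $A^{-1}$, the cells and progressions are found by following $\Psi$ for $K$ steps from every rank. The decision trees and trails take polylogarithmic time per key, and the tables take $o(n)$ time. Each random choice succeeds with constant probability and can be checked and repeated. Since $H_k$ is nonincreasing in $k$, we have proved the main result.

**Theorem 4.8.** *Let $T$ be a text of length $n$ over an alphabet of size $\sigma$, let $L=\log_\sigma n$, and let $\alpha<1$ be a constant. For any $\lambda L^{-1/4}\le\varepsilon\le1$, there is a representation of $T$ in*
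$$nH_k(T)+O(\varepsilon n\log\sigma)\ \text{ bits, simultaneously for all }k\le\alpha L,$$
*that computes any entry of the suffix array or its inverse in $\tilde O(\sqrt L/\varepsilon^2)$ worst-case time. It can be built in $n\log^{O(1)}n$ expected time.*

### 4.7 Searching and Extracting

Let $t_A$ be the time bound of Theorem 4.8.

**Corollary 4.9.** *Within the same space we can extract $\ell$ symbols in $O((1+\ell/L)\,t_A)$ time, count the occurrences of a pattern of length $m$ in $O(m+(1+m/L)\,\lambda t_A)$ time, and then locate each occurrence in $O(t_A)$ time.*

*Proof.* One query to $A^{-1}$, followed by Lemma 4.3, gives $k=\Theta(L)$ consecutive text symbols packed in $O(1)$ words. This proves the extraction bound. It also lets us compare the pattern with the suffix of any given rank in $O((1+m/L)\,t_A)$ time.

Store a PATRICIA tree on the suffixes of every $\lceil\log n\rceil^2$-th rank, in $O(n/\log n)$ bits. A blind search [FG99] places the pattern among these suffixes in $O(m+\lambda)$ time plus one comparison. Two binary searches, each with $O(\lambda)$ comparisons, then give the interval of ranks of the occurrences. Each occurrence is one entry of $A$. ∎

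For $\sigma=\log^{O(1)}n$ and $\varepsilon=\lambda^{-2}$, the index takes $nH_k+o(n)$ bits. It counts in $O(m)+\tilde O(\sqrt{\log n})$ time and locates each occurrence in $\tilde O(\sqrt{\log n})$ time.

### 4.8 Repetitive Texts

Let $r$ be the number of runs in the sequence $T[A[0]-1],\dots,T[A[n-1]-1]$, which is the Burrows–Wheeler transform of $T$.

**Corollary 4.10.** *In Theorem 4.8 and Corollary 4.9, the term $nH_k$ can be replaced by $O(\varepsilon\lambda r\sqrt{\log n\log\sigma})$. In particular, if $r=O(n/(\lambda\sqrt L))$, the whole index takes $O(\varepsilon n\log\sigma)$ bits.*

*Proof.* We show that $W$ has $r+O(n/B)$ runs of equal entries. Take samples $q,q'$ with consecutive ranks in the same block and different phrases. Let $d\ge1$ be the least integer such that $T[q-d]\ne T[q'-d]$, or exactly one of $q-d$ and $q'-d$ is a sample. Since the phrases differ, there is no sample in $[q-d+1,q-1]$. By Fact 2.2, the positions $q-d+1$ and $q'-d+1$ have consecutive ranks.

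If $T[q-d]\ne T[q'-d]$, those two ranks are separated by a run boundary of the transform. Otherwise $q-d$ and $q'-d$ also have consecutive ranks, separated by a block boundary. In either case the boundary determines $q$, as the first sample from $q-d+1$ on. This proves the bound on the runs.

We store one entry per run, in $O(K\log\sigma)$ bits, and find runs with Lemma 2.3. This replaces the codes of Lemma 4.3, and $K\log\sigma=O(\varepsilon\lambda\sqrt{\log n\log\sigma})$. ∎

The corollary matters for moderately repetitive texts. When $r$ is between $n/L$ and $n/(\lambda\sqrt L)$, the $r\log n$ bits of the $r$-index are no fewer than those of the plain text, while regular sampling needs $L/\varepsilon$ steps.

## 5 Range Search

**Theorem 5.1.** *Let $\lambda\log^{-1/4}n\le\varepsilon\le1$. A set of $n$ points on an $n\times n$ grid, one per column, can be stored in $n\log n+O(\varepsilon n\log n)$ bits so that the $occ$ points in a rectangle are reported in $\tilde O((1+occ)\sqrt{\log n}/\varepsilon^3)$ time.*

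*Proof.* Let $K=\lceil\varepsilon\sqrt{\log n}\rceil$. Cut the $\lceil\log n\rceil$ bits of each $y$ coordinate into $D=O(\sqrt{\log n}/\varepsilon)$ digits of $K$ bits, numbered from 0 starting with the most significant. The last digit may be shorter.

*The lists.* As in a wavelet matrix [CNO15], let $P_0$ list the points by $x$ coordinate. For $1\le d\le K$, let $P_{jK+d}$ be $P_{jK}$ stably sorted by the first $d$ bits of digit $j$. By induction, the points that share their first $e$ bits are consecutive in $P_e$ and are sorted by $x$.

We store only the sequences $W_j$ formed by digit $j$ of the points of $P_{jK}$. Each is kept in plain form, with the structure of Theorem 3.5 for $\sigma=2$ and $\delta=\varepsilon$. We also store, for each $j$ and each word $\beta$ of at most $K$ bits, where the points whose digit $j$ starts with $\beta$ begin in $P_{jK+|\beta|}$. As $\lambda\le\varepsilon K$, the total is $n\log n+O(\varepsilon n\log n)$ bits.

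We move between $P_{jK}$ and $P_{jK+d}$ with $prank$ and $pselect$ on $W_j$. For a whole digit we use $rank$ and $select$ instead. Therefore the following two operations need only $O(1)$ prefix queries and $O(D)$ whole-digit queries:

- *decoding* both coordinates of the point at a given position of $P_e$;
- finding the interval of $P_e$ that holds the points with a given $e$-bit prefix and a given range of $x$.

Each takes $\tilde O(K/\varepsilon^3+D/\varepsilon)=\tilde O(\sqrt{\log n}/\varepsilon^2)$ time.

*Reporting.* We use the reduction of [CLP11], applied to groups of points. Cut each $P_e$ into groups of $\lceil1/\varepsilon\rceil$ points. Build range maximum and range minimum structures on the largest and smallest $y$ of the groups. These take $O(1)$ bits per group and answer in constant time without the values [FH11]. They add $O(\varepsilon n\log n)$ bits.

Consider a query $[x_1,x_2]\times[y_1,y_2]$. If $y_1=y_2$, we decode the corresponding interval of the last list. Otherwise let $v$ be the longest common prefix of $y_1$ and $y_2$. We find the intervals for the prefixes $v0$ and $v1$ and the range $[x_1,x_2]$. We must report the points with $y\ge y_1$ in the first and those with $y\le y_2$ in the second.

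In the first interval, decode the at most two groups that it covers partially. Among the remaining groups, find and decode the one with the largest $y$. If it contains no answer, stop. Otherwise report its answers and recurse on both sides. The second interval is symmetric. In total we decode $O(1+occ)$ groups of $O(1/\varepsilon)$ points each. ∎

With $\varepsilon=1/\lambda$, this structure can replace the wavelet tree in the LZ77 index of [Kre10]. For a parsing of $n'$ phrases, the range search then takes $\tilde O(\sqrt{\log n'})$ time per primary occurrence instead of $O(\log n')$. The space changes only in lower-order terms.

## 6 Conclusions

A succinct self-index does not need logarithmic time per occurrence. One compressed copy of the text achieves, up to $\log\log n$ factors, the time that the multilevel suffix array achieves with two. The same holds for the grids used in Lempel–Ziv indexes.

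The results are asymptotic. The factor hidden in Theorem 4.8 is $O(\lambda^{11})$ by our accounting, and we have not implemented the structures. They also do not improve the $O(\log^\theta n)$ time available when a constant factor in space is acceptable.

We have not proved that the exponent $1/2$ is optimal. It comes from balancing the cost of entering a phrase against the cost of walking over phrases. The main open question is whether $o(n\log\sigma)$ extra bits suffice for time $O(\log^\theta n)$ for every $\theta>0$. A second one is how small the extra space can be made while still improving on regular sampling, since our trade-off stops near $\varepsilon=L^{-1/4}$.
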